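\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{const}[subsection]{Construction}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ol}{\overline}
\newcommand{\ket}{\mathrm{k\acute{e}t}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
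\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}
\title[Log hard Lefschetz and weight-monodromy for a Weil cohomology]{Log hard Lefschetz and weight-monodromy\\ for a Weil cohomology in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a Weil cohomology $W$ over $\ol{\F}_p$ for which the log hard Lefschetz conjecture and Kato's weight-monodromy conjecture hold for every projective strictly semistable log scheme over the log point, liftable or not. Correspondences between smooth projective varieties have the same characteristic polynomials on $W$ as on $\ell$-adic cohomology. The Kummer \'etale Betti numbers of a log scheme are bounded by its Betti numbers for $W$, and equality implies both conjectures for Kummer \'etale cohomology. The main step is a positivity theorem for Andr\'e's motivated classes, which we deduce from the hard Lefschetz theorem on high powers of a singular variety.
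\end{abstract}
\maketitle

\section{Introduction}

Kummer \'etale cohomology, developed by Fujiwara, Kato, and Nakayama \cite{Nak1}, now has six operations and Poincar\'e duality by the work of Park \cite{Park}. Two theorems of the classical theory still lack logarithmic counterparts, namely hard Lefschetz and purity.

Let $k=\ol{\F}_p$, and let $X$ be a projective strictly semistable log scheme of pure dimension $n$ over the standard log point of $k$. Let $L$ be an ample class on $X$. The geometric Kummer \'etale cohomology $H^i_\ket(X)$ with coefficients in $\Q_\ell$, $\ell\neq p$, has a weight filtration and a monodromy operator $N$. The \emph{log hard Lefschetz conjecture} and Kato's \emph{weight-monodromy conjecture} assert that
\begin{gather}
\tag{HL} L^r\colon H_\ket^{n-r}(X)\to H_\ket^{n+r}(X),
\\
\tag{WM} N^r\colon \gr_{i+r}H_\ket^i(X)\to \gr_{i-r}H_\ket^i(X)
\end{gather}
are bijective for all $i$ and all $r\geq 0$, see \cite{Nak2}, \cite{Nkj}, and \cite[\S 2]{Ach}. For the special fiber of a semistable scheme over a $p$-adic ring, (WM) is Deligne's weight-monodromy conjecture.

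Let $X^{(t)}$ be the disjoint union of the intersections of $t+1$ distinct irreducible components of $X$. The weight spectral sequence \cite{RZ}, \cite{Nak2}
\begin{equation}
\label{intro.0}
E_1^{a,b}=\bigoplus_{j\geq \max(0,-a)}H^{b-2j}(X^{(a+2j)},\Q_\ell)(-j)\Longrightarrow H_\ket^{a+b}(X)
\end{equation}
degenerates at $E_2$. On the first page, $d_1$, $L$, and $N$ are algebraic correspondences between smooth projective varieties. Hence every Weil cohomology $W$ over $k$ has groups $E_2^{a,b}(X,W)$ with operators $L$ and $N$. We set
\[
\gr_bW^i(X):=E_2^{i-b,b}(X,W),\qquad W^i(X):=\bigoplus_b\gr_bW^i(X).
\]
Our main result is that both conjectures are true for a suitable $W$.

\begin{thm}
\label{intro.1}
Fix a prime $\ell\neq p$. There exists a Weil cohomology $W$ with complex coefficients on smooth projective varieties over $k$ with the following properties, where $(X,L)$ is any pair as above.
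\begin{enumerate}
\item[\textup{(1)}] $W$ satisfies the weak and hard Lefschetz theorems. For a smooth projective variety $Y$, every algebraic self-correspondence of degree $0$ has the same characteristic polynomial on $W^i(Y)$ and on $H^i(Y,\Q_\ell)$.
\item[\textup{(2)}] \emph{Log hard Lefschetz.} For every $r\geq 0$, we have
\[
L^r\colon W^{n-r}(X)\xrightarrow{\simeq}W^{n+r}(X).
\]
\item[\textup{(3)}] \emph{Weight-monodromy.} For every $i$ and $r\geq 0$, we have
\[
N^r\colon \gr_{i+r}W^i(X)\xrightarrow{\simeq}\gr_{i-r}W^i(X).
\]
\item[\textup{(4)}] \emph{Semicontinuity.} We have $\dim\gr_bH_\ket^i(X)\leq \dim \gr_bW^i(X)$ for all $i$ and $b$.
\item[\textup{(5)}] \emph{Comparison.} The conjectures \textup{(HL)} and \textup{(WM)} hold for $X$ if
\begin{equation}
\label{intro.1.1}
\dim H_\ket^*(X)=\dim W^*(X).
\end{equation}
\item[\textup{(6)}] The equality \eqref{intro.1.1} holds if numerical and $\ell$-adic homological equivalence agree on all products $X^{(t)}\times X^{(t')}$.
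\item[\textup{(7)}] If \eqref{intro.1.1} holds for $X$, then it holds for every ample divisor of $X$ that is transversal to all $X^{(t)}$.
\end{enumerate}
\end{thm}

By (1), if $X$ is defined over a finite field, then Frobenius has weight $b$ on $\gr_bW^i(X)$. So the grading in (3) is the grading by Frobenius weights.

\begin{cor}
\label{intro.2}
Let $\cX$ be a projective strictly semistable scheme over the ring of integers of a $p$-adic field, with geometric special fiber $X$. Assume that numerical and $\ell_0$-adic homological equivalence agree on all $X^{(t)}\times X^{(t')}$ for one prime $\ell_0\neq p$. Then the generic fiber of $\cX$ satisfies the weight-monodromy conjecture for every $\ell\neq p$. The assumption holds if every component of every $X^{(t)}$ receives a surjective morphism from a product of smooth projective curves.
\end{cor}

The proofs are completed in \S \ref{proof}. We do not prove (HL) or (WM) for Kummer \'etale cohomology in general, since we do not know \eqref{intro.1.1} for all $X$. The construction of $W$ involves choices, and we make no claim of uniqueness.

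Earlier results relate to ours as follows.
\begin{itemize}
\item (HL) holds when $(X,L)$ is the special fiber of a polarized semistable scheme. Without a lifting, it is known on $H^1$, see \cite{Ach}. Part (2) covers all degrees and needs no lifting.
\item Deligne's conjecture is known for surfaces \cite{RZ}, in equal characteristic \cite{WeilII}, \cite{Ito1}, for $p$-adically uniformized varieties \cite{Ito2}, for complete intersections in toric or abelian varieties \cite{Sch1}, \cite{Wear}, and for hyper-K\"ahler varieties \cite{IZ}. Part (3) concerns $W$, but places no restriction on $X$.
\item M.~Saito \cite[Theorem 0.4]{MSa} and Ito \cite{Ito2} deduce Deligne's conjecture from hypotheses on the strata that include the Hodge standard conjecture. Part (6) and Corollary \ref{intro.2} remove that hypothesis. In particular, by \cite{dJ}, the coincidence of numerical and homological equivalence over $k$ for a single prime implies Deligne's conjecture over $p$-adic fields. Another conditional approach is \cite{KNU}.
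\end{itemize}

Over $\C$, the analogues of (HL) and (WM) follow from the Hodge--Riemann relations on the strata. In characteristic $p$, their expected substitute is the Hodge standard conjecture. It is classical for surfaces, was proved for abelian fourfolds modulo numerical equivalence by Ancona \cite{Anc}, and has been announced for abelian varieties in \cite{OAI}. We need a positivity statement for all varieties, and for more than algebraic classes, because the Laplacian of \eqref{intro.0} involves inverses of Lefschetz operators. The right setting is that of Andr\'e's motivated classes \cite{And}.

Let $R\subset \Q_\ell$ be the ring of intersection numbers of motivated classes. For a motivated class $a$ on a polarized variety, let $\nu(a)\in R$ be the number defined in \S \ref{mot}, which over $\C$ would be the square of the Hodge norm.

\begin{thm}[Theorem \ref{pos.2}]
\label{intro.3}
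There exists a homomorphism $\varphi$ from $R$ to a real closed field such that $\varphi(\nu(a))\geq 0$ for every motivated class $a$ on every polarized variety over $k$.
\end{thm}

The idea is as follows. From a class of negative norm we build a projective variety $T$ with isolated singularities on which the ratio of two Lefschetz operators has a non-real eigenvalue. On a high power of $T$, the arguments of these eigenvalues can be made to add up to $\pi$. This produces a class that contradicts the hard Lefschetz theorem.

Several ingredients are borrowed. Representing cycles by smooth degeneracy loci is due to Kleiman \cite{Kl}, and placing a cycle in a hypersurface with isolated singularities is used by Thomas \cite{Tho}. The passage to a semisimple quotient follows Jannsen \cite{Jan} and Andr\'e \cite{And}. The Laplacian argument in \S \ref{weight} is that of Deligne and Guill\'en--Navarro Aznar \cite{GNA}. The search for a K\"ahler-like cohomology in characteristic $p$ goes back to Weil and Serre \cite{Ser}, see also \cite[\S 9]{Sch2}.

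\subsection*{Organization of the paper}
In \S \ref{mot}, we show that motivated classes become algebraic after multiplication by determinants. In \S \ref{real}, we exclude imaginary eigenvalues of ratios of Lefschetz operators. In \S \ref{cycle}, we construct $T$, and in \S \ref{pos}, we deduce Theorem \ref{intro.3}. We construct $W$ in \S \ref{weil} and study the weight complex in \S \ref{weight}. In \S \ref{proof}, we prove Theorem \ref{intro.1} and Corollary \ref{intro.2}.

\subsection*{Convention}
Varieties are over $k=\ol{\F}_p$. We write $H^*$ for cohomology with coefficients in $\Q_\ell$ and fix an isomorphism $\Q_\ell(1)\simeq \Q_\ell$. Algebraic classes and divisor classes have rational coefficients. A class and its pullbacks are often denoted by the same letter. A \emph{polarized variety} is a smooth projective $k$-scheme with an ample class, and a product carries the sum of the polarizations. By \cite{KM}, the K\"unneth projectors $\pi_i$ are given by algebraic cycles that do not depend on $\ell$.

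A log scheme over the standard log point is \emph{strictly semistable} if its irreducible components are smooth and it is \'etale locally strict smooth over $\Spec k[x_0,\ldots,x_r]/(x_0\cdots x_r)$ with the chart given by the diagonal $\N\to\N^{r+1}$.

\section{From motivated classes to algebraic classes}
\label{mot}

Let $(X,L)$ be a connected polarized variety of dimension $n$. By hard Lefschetz \cite{WeilII}, $L$ belongs to an $\mathfrak{sl}_2$-triple on $H^*(X)$ with lowering operator $\Lambda$, where $[L,\Lambda]=i-n$ on $H^i(X)$. Put $w:=\exp(L)\exp(-\Lambda)\exp(L)$. For a primitive class $x$ of degree $n-m$, we have
\begin{equation}
\label{mot.0.1}
w(L^jx)=(-1)^j\frac{j!}{(m-j)!}L^{m-j}x\qquad (0\leq j\leq m).
\end{equation}
For $x,y\in H^i(X)$, we define
\[
\langle x,y\rangle:=(-1)^{i(i-1)/2}\int_X x\cup w(y),
\]
and we declare different degrees to be orthogonal. For disconnected $X$, we take the orthogonal sum over the components. We write $\nu(x):=\langle x,x\rangle$.

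This form is nondegenerate and $(-1)^i$-symmetric on $H^i(X)$, and the Lefschetz decomposition is orthogonal. If $x$ is primitive of degree $2r=n-m$, then
\begin{equation}
\label{mot.0.2}
\nu(L^jx)=\frac{j!}{(m-j)!}(-1)^r\int_XL^mx^2.
\end{equation}
On a product we have $w_{X\times Y}=w_X\otimes w_Y$. The Koszul sign cancels against the sign in the definition, so
\begin{equation}
\label{mot.0.3}
\langle x\times y,x'\times y'\rangle=\langle x,x'\rangle\langle y,y'\rangle.
\end{equation}

For $m\geq 1$, let $\theta_m\in H^*(X\times X)$ be the class of the inverse of $L^m\colon H^{n-m}(X)\to H^{n+m}(X)$, extended by zero in other degrees. The \emph{motivated classes} form the smallest collection of $\Q$-subalgebras of the even cohomology rings of smooth projective varieties that contains the algebraic classes and all $\theta_m$ and is stable under pullback and pushforward. A linear map $H^*(X)\to H^*(Y)$ is \emph{motivated} if its class is. The operators $\Lambda$, $w^{\pm1}$, and the projectors of the Lefschetz decomposition are motivated, since they are rational noncommutative polynomials in $L$, the $\pi_i$, and the $\theta_m$. The ring $R\subset\Q_\ell$ is the ring of motivated classes on $\Spec k$.

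\begin{prop}
\label{mot.1}
Let $a$ be a motivated class on a smooth projective variety. Then there exist a polarized variety $(Y,L_Y)$ and a homogeneous algebraic class $s$ on $Y$ such that
\[
L_Ys=0,\qquad \nu(s)\in\Q_{>0},\qquad a\times s\text{ is algebraic.}
\]
\end{prop}
\begin{proof}
The first two conditions on $s$ are stable under external products by \eqref{mot.0.3}. Hence the classes $a$ for which the statement holds form $\Q$-subalgebras stable under pullback and pushforward. They include the algebraic classes, by taking $Y=\Spec k$. It remains to treat the classes $\theta_m$ of a connected polarized variety $(X,L)$ of dimension $n$.

Fix a parity, and let $V$ be the sum of the $H^{n+m}(X)$ over all $m\geq 1$ of that parity. We may assume $b:=\dim V>0$. Poincar\'e duality identifies $V^\vee$ with the sum of the corresponding $H^{n-m}(X)$. The following two tensors are algebraic:
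\begin{itemize}
\item the canonical element $u\in V^\vee\otimes V$, whose homogeneous components are K\"unneth components of the diagonal up to sign;
\item the sum $c\in V\otimes V$ of the classes of the correspondences $L^m\circ\pi_{n-m}$.
\end{itemize}
By hard Lefschetz, $c=\sum_i e_i\otimes f_i$ for two bases $(e_i)$ and $(f_i)$ of $V$. Put $c^{-1}:=\sum_i e_i^*\otimes f_i^*$. Up to sign and the order of the factors, the homogeneous components of $c^{-1}$ are the $\theta_m$.

All classes in $V$ and $V^\vee$ have degrees of the same parity. So each permutation of tensor factors agrees, up to an overall sign, with the map induced by a permutation of the factors of a power of $X$. In particular, the antisymmetrizing projector $\Alt$ on $V^{\otimes b}$ is algebraic. Put $e:=\Alt(e_1\otimes\cdots\otimes e_b)$ and $f:=\Alt(f_1\otimes\cdots\otimes f_b)$. After regrouping the factors, we have
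\begin{gather*}
s:=(\Alt\otimes\Alt)(c^{\otimes b})=b!\,e\otimes f,
\\
(1\otimes1\otimes\Alt\otimes\Alt)(u\otimes u\otimes c^{\otimes(b-1)})=\tfrac1b\,c^{-1}\otimes s.
\end{gather*}
Thus $s$ is a homogeneous algebraic class on $Y:=X^{2b}$, and each $\theta_m\times s$ is algebraic.

The operator $L$ preserves $V$ and is nilpotent. It acts on $e$ and $f$ through its trace, so $L_Ys=0$. By \eqref{mot.0.3}, $\nu(s)$ is the square of $\det(\langle f_i,e_j\rangle)$, which is the determinant of the endomorphism $y\mapsto\sum_i\langle f_i,y\rangle e_i$ of $V$. On $H^{n+m}(X)$ this endomorphism is $\pm L^mw$. Its eigenvalues are nonzero rational numbers by \eqref{mot.0.1}, so $\nu(s)\in\Q_{>0}$.
\end{proof}

\section{Ratios of Lefschetz operators}
\label{real}

For an integral projective variety $T$ of dimension $n$, let $\IH^*(T)$ be its intersection cohomology with coefficients in $\ol{\Q}_\ell$, placed in degrees $0$ to $2n$. We recall a standard form of hard Lefschetz.

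\begin{lem}
\label{real.1}
Let $L_1,\ldots,L_m$ be ample classes on $T$. Then
\[
L_1\cdots L_m\colon \IH^{n-m}(T)\to \IH^{n+m}(T)
\]
is bijective.
\end{lem}
\begin{proof}
We show that $L_1\cdots L_m\colon H^{-m}(P,K)\to H^m(P,K)$ is bijective for every pure perverse sheaf $K$ on a projective scheme $P$. For $m=1$, this is \cite[Th\'eor\`eme 5.4.10]{BBD}.

Let $m\geq2$. We may assume that $L_m$ is very ample. Let $i\colon D\to P$ be a general member of $\lvert L_m\rvert$. Then $i^!K\simeq i^*K[-2]$, the complex $K':=i^*K[-1]$ is pure perverse, and $L_m$ is the composite of restriction to $D$ and the Gysin map. Since $P-D$ is affine, Artin vanishing shows that the restriction $H^{-m}(P,K)\to H^{-(m-1)}(D,K')$ and the Gysin map $H^{m-1}(D,K')\to H^m(P,K)$ are bijective. We conclude by induction.
\end{proof}

The next result is the source of all the signs in this paper.

\begin{prop}
\label{real.2}
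Let $A$ be an ample class and $D$ a Cartier divisor class on $T$. Assume that $0\neq u\in \IH^{n-1}(T)$ and $\delta\in\ol{\Q}_\ell$ satisfy
\[
Du=\delta Au,\qquad A^2u=0.
\]
Then $\delta^2$ is not a negative rational number.
\end{prop}
\begin{proof}
Assume that it is, and embed $\Q(\delta)$ in $\C$. Choose a rational number $\epsilon>0$ such that $A\pm\epsilon D$ are ample, and put
\[
\Sigma:=\{a+b\delta: a,b\in\Q,\ \lvert b\rvert<\epsilon a\}.
\]
Since $\delta$ is purely imaginary, $\Sigma$ is the set of points of $\Q(\delta)$ in an open sector $\lvert\arg z\rvert<\vartheta$. For $z=a+b\delta\in\Sigma$, the class $A(z):=aA+bD$ is ample. The hypotheses give
\[
A(z)u=zAu,\qquad A(z)A(z')u=0.
\]

Let $(z_{ji})$ be an $m\times m$ matrix with entries in $\Sigma$. The classes $L_j:=\sum_i\mathrm{pr}_i^*A(z_{ji})$ are ample on $T^m$. By the K\"unneth formula, $u^{\otimes m}$ is a nonzero element of $\IH^{mn-m}(T^m)$. When we expand $L_1\cdots L_mu^{\otimes m}$, a term vanishes unless it acts exactly once on each factor. Hence
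\[
L_1\cdots L_m\,u^{\otimes m}=\per(z_{ji})\,(Au)^{\otimes m},
\]
where $\per$ is the permanent. Lemma \ref{real.1} implies $\per(z_{ji})\neq0$.

We now find such a matrix with permanent zero. Choose $z\in\Sigma$ with $0<\arg z<\vartheta$. The arguments of the powers of $z$ advance in steps smaller than $\vartheta$, so $-z^{1-m}\in\Sigma$ for some $m\geq2$. With indices modulo $m$, set
\[
z_{11}=y,\qquad z_{jj}=z\ \ (j\neq1),\qquad z_{j,j+1}=1,
\]
and let all other entries be $\eta$. The permanent is $yP(\eta)+Q(\eta)$ for polynomials $P$ and $Q$ over $\Q(\delta)$. For $\eta=0$, only the identity and one $m$-cycle contribute, so $P(0)=z^{m-1}$ and $Q(0)=1$. For a small rational $\eta>0$, the number $y:=-Q(\eta)/P(\eta)$ is close to $-z^{1-m}$ and so lies in $\Sigma$. This is a contradiction.
\end{proof}

\section{A singular variety attached to a cycle}
\label{cycle}

This section contains the main geometric construction. We often use the following form of weak Lefschetz: if $B\subset X$ is obtained from a smooth projective variety by successively taking smooth ample divisors, then pushforward to $X$ is injective on $H^j(B)$ for $j>\dim B$.

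\begin{lem}
\label{cycle.1}
Let $\pi\colon T\to T_1$ be the blow-up of a smooth projective variety along a complete intersection $Y$ of codimension $2$, possibly singular. Let $q\colon E\to Y$ be the exceptional $\P^1$-bundle. For $y\in H^j(T)$, put $\res(y):=q_*(y|_E)\in H^{j-2}(Y)$. If $\res(y)=0$ and $\pi_*y=0$, then $y=0$.
\end{lem}
\begin{proof}
Here $\pi_*$ is defined by the fundamental class of $T$ and Poincar\'e duality on $T_1$, so $\pi_*\pi^*=1$. Proper base change gives a triangle $\Q_\ell\to R\pi_*\Q_\ell\to\Q_{\ell,Y}[-2]$ whose second map induces $\res$. Hence $y$ is a pullback, and $y=\pi^*\pi_*y=0$.
\end{proof}

\begin{prop}
\label{cycle.2}
Let $(X,h)$ be a connected polarized variety of dimension $n\geq 2e+1$, where $e\geq2$. Let $a\in H^{2n-2e}(X)$ be an algebraic class with $ha=0$. Then $\nu(a)$ is not a negative rational number.
\end{prop}
\begin{proof}
Put $m:=n-2e$. Then $a=h^ma_0$ for a primitive class $a_0\in H^{2e}(X)$. Assume $\nu(a)\in\Q_{<0}$. By \eqref{mot.0.2}, this means
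\[
(-1)^e\int_Xh^ma_0^2\in\Q_{<0}.
\]
This condition is unaffected by multiplying $h$ by a positive rational number or $a$ by a nonzero one. So we may assume that $h=c_1(\cO(1))$ is very ample.

\smallskip
Step 1. \emph{A smooth representative.}
After rescaling $a$, we have $a=\ch(\cE')-\ch(\cE'')$ for vector bundles $\cE'$ and $\cE''$. Put $g:=n-e$. Choose a surjection $\cO(-j)^{M}\to\cE''$ with $M\geq g$, and let $\cE$ be the direct sum of its kernel and $\cE'$. Then $\cE$ has rank $M$, and $\ch(\cE)=a+M\exp(-jh)$. Newton's identities give
\[
c_g(\cE(i))\in\pm(g-1)!\,a+\Q h^g
\]
for every $i$.

For $i\gg0$, the bundle $\cE(i)\boxtimes\cO(1)$ on $X\times\P^{M-g}$ is ample, and its sections generate its $1$-jets. The zero scheme $Z$ of a general section is therefore smooth of dimension $e$. It is nonempty and connected by the Lefschetz theorem for ample bundles. (The proof of \cite[Theorem 7.1.1]{Laz} applies here, using Artin vanishing.) The section is a general map $\cO^{M-g+1}\to\cE(i)$. Its kernel has dimension at most $1$ at every point, since the locus where it is larger has expected codimension $2(g+1)>n$. Hence $Z\to X$ is a closed immersion, and $[Z]=c_g(\cE(i))$. After rescaling $a$ again, we have
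\[
[Z]\in a+\Q h^{n-e}.
\]

Step 2. \emph{Reduction to $n=2e+1$.}
In a smooth projective variety of dimension greater than $2e$, a general hypersurface of large degree containing $Z$ is smooth. Indeed, Bertini applies outside $Z$. Along $Z$, the differential of the equation is a general section of a globally generated bundle of rank greater than $e$.

So there is a smooth complete intersection $X'\supset Z$ of dimension $2e+1$, of class $\mu h^{m-1}$ with $\mu>0$. Put $x:=\mu^{-1}a_0|_{X'}$. Pushing forward to $X$ and using weak Lefschetz, we get $h^2x=0$ and $[Z]\in hx+\Q h^{e+1}$ on $X'$. Also, $\int_{X'}hx^2=\mu^{-1}\int_Xh^ma_0^2$.

Replace $X$ by $X'$, so that $n=2e+1$. Put $L:=dh$ for a large integer $d$, and replace $x$ by $x/d$. Then
\begin{equation}
\label{cycle.2.1}
[Z]=Lx+cL^{e+1},\qquad L^2x=0,\qquad \alpha:=(-1)^e\int_XLx^2\in\Q_{<0},
\end{equation}
where $c=(L^e\cdot Z)/(L^{2e+1})$.

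\smallskip
Step 3. \emph{Three classes on a complete intersection.}
Let $S_0$ and $S_1$ be general members of $\lvert L\rvert$ containing $Z$, and let $S_2$ and $S_3$ be general members of $\lvert L\rvert$. As in Step 2, $S_0$ is smooth. Put
\[
Y:=S_0\cap S_1,\qquad B_0:=S_0\cap S_2,\qquad B:=Y\cap S_3.
\]
The scheme $Y$ has dimension $2e-1$ and is smooth outside $Z$. It is singular at a point of $Z$ only if two general sections of the globally generated bundle $N^\vee_{Z/X}(L)$ of rank $e+1$ are dependent there. This happens at finitely many points. So $Y$ has isolated singularities, and $B_0$, $B$, and $Z\cap B$ are smooth.

We claim that
\begin{equation}
\label{cycle.2.2}
\text{$y\in H^{2e}(Y)$ is zero if its pushforward to $X$ and $\textstyle\int_Zy$ are zero.}
\end{equation}
Equivalently, $H_{2e}(Y)$ is spanned by $[Z]$ and $H^{2e-2}(X)\cap[Y]$. Let $\widetilde X$ be the blow-up of $X$ along $Z$. For large $d$, the strict transforms of $S_0$ and $S_1$ are general very ample divisors on $\widetilde X$. Their intersection $\widetilde Y$ is a resolution of $Y$. Since $Y$ has isolated singularities, $H_{2e}(Y)$ is the intersection cohomology of $Y$ in degree $2e-2$. The decomposition theorem \cite{BBD} then shows that $H^{2e-2}(\widetilde Y)\to H_{2e}(Y)$ is surjective. By weak Lefschetz, $H^{2e-2}(\widetilde Y)=H^{2e-2}(\widetilde X)$. This group is spanned by pullbacks from $X$ and classes supported on the exceptional divisor. The latter map to the image of $H_{2e}(Z)=\Q_\ell[Z]$. This proves \eqref{cycle.2.2}.

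Define algebraic classes
\[
v:=[Z]-cL^e\in H^{2e}(S_0),\qquad v_B:=[Z\cap B]-cL^{e-1}\in H^{2e-2}(B).
\]
Their pushforwards to $X$ are $Lx$ and $L^2x=0$, respectively. Hence weak Lefschetz gives
\begin{equation}
\label{cycle.2.3}
Lv=0,\qquad Lv_B=0,\qquad v|_{B_0}=0,\qquad x|_{B_0}=0.
\end{equation}
Put
\[
\omega:=(-1)^e\int_Zv\in\Q,\qquad\beta:=(-1)^{e-1}\int_{Z\cap B}v_B\in\Q.
\]
The self-intersection formula for $Z\cap B$ in $B$ gives
\[
\beta=(-1)^{e-1}\left(\int_Z\frac{L\,c(N_{Z/X})}{(1+L)^2}-\frac{(L^e\cdot Z)^2}{(L^{2e+1})}\right)=e\,(h^e\cdot Z)\,d^e+O(d^{e-1}).
\]
We take $d$ so large that $\beta>0$.

The divisor $B$ lies in the smooth locus of $Y$, so there is a Gysin map $i_*\colon H^{2e-2}(B)\to H^{2e}(Y)$. The three classes $x|_Y$, $v|_Y$, and $-i_*v_B$ push forward to $\pm L^2x=0$ on $X$. Their integrals over $Z$ are $(-1)^e$ times $\alpha$, $\omega$, and $\beta$. By \eqref{cycle.2.2}, we get
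\begin{equation}
\label{cycle.2.4}
x|_Y=-\frac{\alpha}{\beta}\,i_*v_B,\qquad v|_Y=-\frac{\omega}{\beta}\,i_*v_B.
\end{equation}

Step 4. \emph{The variety $T$.}
Let $T_1\subset X\times\P^1$ be the blow-up of $X$ along $B_0$. It is smooth, and $S_0$ is a fiber of $T_1\to\P^1$. Let $F$ be the class of a fiber. Both $x|_{S_0}$ and $v$ push forward to $Lx$ on $X$ and vanish on $B_0$. Lemma \ref{cycle.1} for $T_1\to X$ shows that
\begin{equation}
\label{cycle.2.5}
\text{both $x|_{S_0}$ and $v$ push forward to $Lx$ on $T_1$.}
\end{equation}

View $Y$ as a subscheme of the fiber $S_0\subset T_1$. Let $\pi\colon T\to T_1$ be the blow-up along $Y$, with exceptional divisor $q\colon E\to Y$. Let $G\simeq S_0$ be the strict transform of $S_0$. It has class $F-E$ and meets $E$ in a section of $q$.

Locally, $T$ is the hypersurface $\lambda_0f_1=\lambda_1f_0$ in $T_1\times\P^1$, where $f_0$ is an equation of the fiber $S_0$ and $f_1$ is an equation of $S_1$. Since $df_0\neq0$ along $S_0$, there is at most one singular point of $T$ over each singular point of $Y$, and there are no others. These points have $\lambda_0\neq0$, whereas $G=\{\lambda_0=0\}$. Thus $T$ has isolated singularities, and $G$ lies in the smooth locus $T^\circ$. After extending coefficients to $\ol{\Q}_\ell$, we therefore have
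\[
\IH^{n-1}(T)=H^{n-1}(T^\circ),\qquad \IH^j(T)=H^j(T)=H^j_c(T^\circ)\quad(j>n).
\]
A smooth projective divisor contained in $T^\circ$ acts on $\IH^{n-1}(T)$ by restriction followed by the Gysin map. The classes $L$, $F$, and $G$ are represented by such divisors, namely the preimage of $S_3$, a general fiber, and $G$ itself.

\smallskip
Step 5. \emph{The action of $L$, $F$, and $G$.}
Consider the classes $x$ and
\[
r:=[q^{-1}(Z)]-cL^{e-1}E
\]
in $H^{2e}(T^\circ)=\IH^{n-1}(T)$. The class $r$ vanishes on a general fiber, so $Fr=0$. We have $Fx=Lx$ by \eqref{cycle.2.5}. Also, $r|_G=v$, and $Lr$ is the Gysin image of the class $q^*v_B$ on $q^{-1}(B)$. On the fibers of $q$, the divisor $G$ has degree $1$ and $E$ has degree $-1$. Using \eqref{cycle.2.5}, we obtain the following table:
\[
\begin{array}{c|cccc}
y&Lx&Lr&Gx&Gr\\
\hline
\pi_*y&Lx&0&Lx&Lx\\
\res(y)&0&-i_*v_B&x|_Y&v|_Y
\end{array}
\]
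Since $\alpha$ and $\beta$ are nonzero, $Lx$ and $Lr$ are linearly independent. Lemma \ref{cycle.1} and \eqref{cycle.2.4} give
\[
Gx=Lx+\frac{\alpha}{\beta}Lr,\qquad Gr=Lx+\frac{\omega}{\beta}Lr.
\]
Hence every divisor class $D$ in the $\Q$-span of $L$, $F$, and $G$ maps the span of $x$ and $r$ to the span of $Lx$ and $Lr$, by a rational matrix $M_D$. With $J:=\mathrm{diag}(\alpha,\beta)$, we have
\begin{equation}
\label{cycle.2.6}
JM_L=\begin{pmatrix}\alpha&0\\0&\beta\end{pmatrix},\qquad
JM_F=\begin{pmatrix}\alpha&0\\0&0\end{pmatrix},\qquad
JM_G=\begin{pmatrix}\alpha&\alpha\\\alpha&\omega\end{pmatrix}.
\end{equation}

Moreover, $L$, $F$, and $G$ all kill $Lx$ and $Lr$. For $Lx=Fx$, this holds because $L^2x=0$ and $F$ is trivial on a fiber and on $G$. For $Lr$, we use $Fr=0$, together with the fact that $L^2r$ and $LGr$ are the Gysin images of $q^*(Lv_B)$ and $Lv$. These vanish by \eqref{cycle.2.3}.

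\smallskip
Step 6. \emph{An imaginary eigenvalue.}
The class $L+F$ is ample on $T_1$, and $G$ is $\pi$-ample. So the span of $L$, $F$, and $G$ contains an ample class $A_0$. Since $L$ is nef, $A:=L+\epsilon A_0$ is ample for every rational $\epsilon>0$. As $\alpha<0<\beta$, the symmetric matrix $JM_A$ has negative determinant for small $\epsilon$.

Choose a basis of $\Q^2$ in which the form $JM_A$ is $\mathrm{diag}(t_1,t_2)$, so that $t_1t_2<0$. The matrices \eqref{cycle.2.6} span all rational symmetric $2\times2$ matrices. So we can choose $D$ such that the form $JM_D$ is $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in this basis. Then $(M_A^{-1}M_D)^2=(t_1t_2)^{-1}$.

An eigenvector of $M_A^{-1}M_D$ gives a nonzero linear combination $u$ of $x$ and $r$ with $Du=\delta Au$ and $\delta^2=(t_1t_2)^{-1}\in\Q_{<0}$. Step 5 shows $A^2u=0$. This contradicts Proposition \ref{real.2}.
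\end{proof}

\section{Positivity for motivated classes}
\label{pos}

\begin{prop}
\label{pos.1}
Let $a_1,\ldots,a_r$ be motivated classes on polarized varieties $(X_i,L_i)$, and let $c_1,\ldots,c_r\in\Q_{>0}$. Then $\sum_ic_i\nu(a_i)$ is not a negative rational number.
\end{prop}
\begin{proof}
Assume that it is. We modify the data several times while keeping this property.

Apply the Lefschetz decomposition to each $a_i$. By \eqref{mot.0.2}, we may replace each component by the top element of its Lefschetz string. So we may assume that each $a_i$ is homogeneous and $L_ia_i=0$. By Proposition \ref{mot.1} and \eqref{mot.0.3}, we may also assume that each $a_i$ is algebraic. Passing to components, we may assume that each $X_i$ is connected.

The difference of the two rulings of $\P^1\times\P^1$ is killed by their sum and has $\nu=2$. Taking external products with copies of it, we may assume that all $a_i$ are classes of cycles of one dimension $e\geq2$.

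The class $\pt_i$ of a point of $X_i$ is killed by $L_i$, and $\nu(\pt_i)\in\Q_{>0}$ by \eqref{mot.0.2}. After multiplying the sum by a positive integer and repeating terms, we may assume $c_i=\nu(\pt_i)^{-1}$. On $X:=X_1\times\cdots\times X_r\times\P^1$, consider
\[
a:=\sum_i\pt_1\times\cdots\times\pt_{i-1}\times a_i\times\pt_{i+1}\times\cdots\times\pt_r\times\pt.
\]
This is the class of a cycle of dimension $e$, and it is killed by the polarization. Its terms lie in different K\"unneth summands, so they are orthogonal. By \eqref{mot.0.3}, $\nu(a)$ is a positive rational multiple of $\sum_ic_i\nu(a_i)$.

Finally, some $a_i$ is nonzero and is killed by $L_i$. Hard Lefschetz gives $\dim X_i\geq2e$, so $\dim X\geq2e+1$. This contradicts Proposition \ref{cycle.2}.
\end{proof}

\begin{thm}
\label{pos.2}
There exist a countable real closed field $\bR$ and a homomorphism $\varphi\colon R\to\bR$ such that $\varphi(\nu(a))\geq0$ for every motivated class $a$ on every polarized variety.
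\end{thm}
\begin{proof}
Let $P\subset R$ be the set of finite sums of the numbers $\nu(a)$. It contains all squares, as we see on $\Spec k$. It is closed under addition, and under multiplication by \eqref{mot.0.3}. Proposition \ref{pos.1} shows $-1\notin P$.

A subset of a commutative ring with these properties is contained in a prime cone \cite[\S 4.3]{BCR}. That is, there are a prime ideal $\mathfrak p$ and an ordering of the fraction field of $R/\mathfrak p$ for which the image of $P$ is nonnegative. Let $\bR$ be the real closure of this ordered field. It is countable because $k$, and hence $R$, is countable.
\end{proof}

\section{Construction of the Weil cohomology}
\label{weil}

Let $\cC$ be the $R$-linear additive category whose objects are the spaces $H^*(X)$ for polarized varieties $X$ and whose morphisms are the motivated maps. We give it the tensor product and the symmetry of ordinary vector spaces, without Koszul signs. This symmetry is motivated because the $\pi_i$ are. The form $\langle\,,\rangle$ makes each object self-dual. So $\cC$ is rigid, and its categorical trace is the ordinary trace.

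For a morphism $f$ of $\cC$, define the morphism $f^\dagger$ by $\langle fx,y\rangle=\langle x,f^\dagger y\rangle$. Motivated maps preserve the parity of degrees, so $\dagger$ is an involution. Write $f=\sum_i\langle x_i,-\rangle y_i$. Then $a_f:=\sum_ix_i\times y_i$ is a motivated class. Checking on maps of rank one and using \eqref{mot.0.3}, we find
\begin{equation}
\label{weil.0.1}
\tr(f^\dagger g)=\langle a_f,a_g\rangle.
\end{equation}

\begin{const}
\label{weil.1}
Fix $\varphi\colon R\to\bR$ as in Theorem \ref{pos.2}. Extend the scalars of $\cC$ along $\varphi$. Then divide by the tensor ideal of morphisms $f$ such that $\tr(gf)=0$ for all $g$. Let $\cT$ be the idempotent completion of the quotient. We keep the same notation for objects and morphisms of $\cC$ and their images in $\cT$.
\end{const}

\begin{prop}
\label{weil.2}
The category $\cT$ is semisimple Tannakian over $\bR$. The involution $\dagger$ descends to the morphisms in $\cT$ between objects of $\cC$, and $\tr(f^\dagger f)>0$ for every such $f\neq0$.
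\end{prop}
\begin{proof}
Let $f_1,\ldots,f_r\colon H^*(X)\to H^*(Y)$ be motivated maps, and consider the symmetric matrix $\bigl(\varphi\tr(f_i^\dagger f_j)\bigr)$. By \eqref{weil.0.1} and Theorem \ref{pos.2}, it is positive semidefinite over the fraction field of $\varphi(R)$, hence over $\bR$. Its rank is at most $\dim H^*(X\times Y)$, since the larger minors already vanish in $R$.

The ideal in Construction \ref{weil.1} is the radical of the form $\tr(f^\dagger g)$, and $\dagger$ is an isometry for this form. This proves the second assertion and shows that the morphism spaces of $\cT$ are finite dimensional.

In particular, $f^\dagger f=0$ implies $f=0$, so a nilpotent self-adjoint element is zero. If $f$ is in the Jacobson radical of the endomorphism algebra of $H^*(X)$ in $\cT$, then $f^\dagger f$ is nilpotent, so $f=0$. Thus these algebras are semisimple, and $\cT$ is semisimple abelian by \cite[Lemma 2]{Jan}.

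The category $\cT$ is rigid, its unit has endomorphism ring $\bR$, and every object has a vanishing exterior power. Such a category is Tannakian by \cite[Th\'eor\`eme 7.1]{DelT}.
\end{proof}

\begin{const}
\label{weil.3}
Choose a fiber functor on $\cT$ over a field. After choosing bases, it is defined over a countable subfield, since $\cT$ is countable. Embedding that subfield in $\C$, we obtain a fiber functor $W$ with values in complex vector spaces. For a smooth projective variety $X$, we set
\[
W^*(X):=W(H^*(X)),\qquad W^i(X):=\text{the image of }W(\pi_i).
\]
Pullbacks, cup products, trace maps, K\"unneth isomorphisms, and cycle classes for $H^*$ are morphisms of $\cC$. The axioms of a Weil cohomology are identities between such morphisms, with the class of the diagonal witnessing Poincar\'e duality. Hence $W^*$ is a Weil cohomology.
\end{const}

\begin{lem}
\label{weil.4}
Let $f$ be a motivated map. Then $\rk W(f)\leq\rk f$. If $f$ is an algebraic endomorphism, then $f$ and $W(f)$ have the same characteristic polynomial. This polynomial is rational, and it is the same for the action of the cycle on $\ell'$-adic cohomology for every $\ell'\neq p$.
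\end{lem}
\begin{proof}
If $\bigwedge^rf=0$, then $\bigwedge^rW(f)=0$ because $W$ is a symmetric tensor functor. This gives the inequality.

We have $\tr W(f^j)=\varphi(\tr f^j)$ for all $j\geq0$. If $f$ is algebraic, then $\tr f^j$ is an intersection number of algebraic cycles, since the $\pi_i$ are algebraic. It is therefore rational and independent of $\ell$.
\end{proof}

\section{Hodge theory on the weight complex}
\label{weight}

Let $(X,L)$ be as in the introduction, and polarize each $X^{(t)}$ by $L$. After ordering the components of $X$, we have the alternating sum of restriction maps and its transpose, the alternating sum of Gysin maps:
\[
\rho\colon H^i(X^{(t)})\to H^i(X^{(t+1)}),\qquad\gamma\colon H^i(X^{(t)})\to H^{i+2}(X^{(t-1)}).
\]
The summands of the first page of \eqref{intro.0} are the $H^*(X^{(t)})(-j)$ with $0\leq j\leq t$. The differential is $\rho+\gamma$, and $L$ acts by cup product. The operator $N$ is the identity from the summand $(t,j)$ to the summand $(t,j-1)$, and it is zero for $j=0$. See \cite{RZ}, \cite{Nak2}, and \cite{Nkj}. We use the signs of \cite{TSa}. Other conventions differ from these by signs on the summands.

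Let $S_t\subset\Q[\xi,\eta]$ be the space of forms of degree $t$. Attach the monomial $\xi^j\eta^{t-j}/j!$ to the summand $(t,j)$. Then the first page becomes
\[
M=\bigoplus_tH^*(X^{(t)})\otimes S_t,\qquad d=\rho\,\eta+\gamma\,\partial_\xi,\qquad N=\eta\,\partial_\xi.
\]
Put $\Lambda':=\xi\partial_\eta$. The pairs $(L,\Lambda)$ and $(N,\Lambda')$ generate two commuting actions of $\mathfrak{sl}_2$ on $M$. On $E_1^{a,b}$, we have
\[
[L,\Lambda]=a+b-n,\qquad [N,\Lambda']=a.
\]
The differential $d$ commutes with $L$ and $N$ and has weight $1$ for both actions.

Give $\Q[\xi,\eta]$ the positive definite form for which the monomials are orthogonal and $\xi^i\eta^j$ has square length $i!\,j!$. Then $\xi^\dagger=\partial_\xi$ and $\eta^\dagger=\partial_\eta$. Give $M$ the tensor product form, and let $\dagger$ denote adjoints for it.

\begin{lem}
\label{weight.1}
We have $d^\dagger=-[\Lambda,[\Lambda',d]]$. The operator $\Delta:=dd^\dagger+d^\dagger d$ preserves the bigrading and commutes with $d$, $L$, and $N$.
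\end{lem}
\begin{proof}
The sign $(-1)^{i(i-1)/2}$ changes when $i$ increases by $2$. So the projection formula gives
\[
\rho^\dagger=w^{-1}\gamma w,\qquad\gamma^\dagger=-w^{-1}\rho w.
\]
If an operator $f$ commutes with $L$ and has weight $1$, then \eqref{mot.0.1} for the adjoint action gives $w^{-1}fw=[\Lambda,f]$. Hence
\[
d^\dagger=[\Lambda,\gamma]\,\partial_\eta-[\Lambda,\rho]\,\xi.
\]
Since $[\Lambda',d]=\rho\,\xi-\gamma\,\partial_\eta$, the first assertion follows.

It implies $[L,d^\dagger]=-[\Lambda',d]$ and $[N,d^\dagger]=-[\Lambda,d]$. Therefore
\[
[L,\Delta]=-[\Lambda',d^2]=0,\qquad[N,\Delta]=-[\Lambda,d^2]=0.
\]
Finally, $\Delta$ commutes with $d$ because $d^2=0$, and $d$ and $d^\dagger$ have opposite bidegrees.
\end{proof}

The monomial basis makes $M$ an object of $\cC$, and all the above operators are motivated.

\begin{thm}
\label{weight.2}
In $\cT$, the cohomology of $(M,d)$ is isomorphic to a direct summand of $M$, compatibly with the bigrading, $L$, and $N$.
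\end{thm}
\begin{proof}
We work in the endomorphism algebra of $M$ in $\cT$. Write an element $f$ as a block matrix $(f_{ij})$ using the monomial basis. Then $\tr(f^\dagger f)$ is a combination of the $\tr(f_{ij}^\dagger f_{ij})$ with positive rational coefficients. By Proposition \ref{weil.2}, it is positive unless $f=0$.

Every element of the finite dimensional algebra $\bR[\Delta]$ is self-adjoint. So this algebra has no nonzero nilpotents, and it is a product of fields. Hence it contains an idempotent $\varepsilon$ such that $\Delta\varepsilon=0$ and $\Delta$ is invertible on $(1-\varepsilon)M$. By Lemma \ref{weight.1}, $\varepsilon$ preserves the bigrading and commutes with $d$, $L$, and $N$. We have
\[
0=\tr(\varepsilon\Delta\varepsilon)=\tr\bigl((d\varepsilon)^\dagger d\varepsilon\bigr)+\tr\bigl((d^\dagger\varepsilon)^\dagger d^\dagger\varepsilon\bigr).
\]
Positivity gives $d\varepsilon=0$. On $(1-\varepsilon)M$, the map $\Delta$ is both invertible and null-homotopic, so this complex is acyclic. Thus the cohomology of $M$ is $\varepsilon M$.
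\end{proof}

\section{Proof of Theorem \ref{intro.1}}
\label{proof}

We take $W$ from Construction \ref{weil.3}.

(1) The statement on characteristic polynomials is Lemma \ref{weil.4}. In particular, $W^i(Y)$ and $H^i(Y)$ have the same dimension. Hard Lefschetz holds because the $\theta_m$ are motivated.

Let $i\colon D\to Y$ be a smooth ample divisor of class $L$. In degree $\dim Y-m$ with $m\geq1$, the map $i^*$ has the motivated left inverse $\theta_mL^{m-1}i_*$. So $W(i^*)$ is injective in that degree. For $m\geq2$ it is bijective, by comparing dimensions.

(2), (3) The maps $L^r\colon E_1^{a,b}\to E_1^{a,b+2r}$ for $a+b=n-r$ and $N^r\colon E_1^{-r,i+r}\to E_1^{r,i-r}$ have motivated inverses. So they are isomorphisms in $\cT$. By Theorem \ref{weight.2}, they induce isomorphisms on the cohomology of $(M,d)$ in $\cT$. Now apply the exact functor $W$.

(4) The terms of the first page have the same dimensions in both theories. Apply Lemma \ref{weil.4} to the homogeneous components of $d$.

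(5) The total dimension of the cohomology of $(M,d)$ is $\dim M-2\rk d$. Hence \eqref{intro.1.1} is equivalent to
\begin{equation}
\label{proof.1}
\rk d=\rk W(d).
\end{equation}
Assume this. By Lemma \ref{weil.4}, the same equality holds for every homogeneous component of $d$. So each $E_2^{a,b}$ has the same dimension in both theories.

Let $f\colon E_1^{a,b}\to E_1^{a',b'}$ be one of the maps $L^r$ or $N^r$ above. Consider the motivated map
\[
E_1^{a,b}\oplus E_1^{a'-1,b'}\to E_1^{a+1,b}\oplus E_1^{a',b'},\qquad(x,y)\mapsto(dx,\,fx+dy).
\]
In either theory, its rank is the sum of the ranks of the two components of $d$ that occur and the rank of $f$ on $E_2^{a,b}$. By Lemma \ref{weil.4}, the rank of $f$ on the $\ell$-adic $E_2^{a,b}$ is at least its rank on $E_2^{a,b}(X,W)$. There $f$ is bijective, so it is bijective on the $\ell$-adic second page too. Since \eqref{intro.0} degenerates at $E_2$, we obtain (HL) and (WM).

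(6) View $d$ as an endomorphism of the motive $\bigoplus_{t,j}h(X^{(t)})(-j)$. Modulo numerical equivalence, the endomorphism algebra of this motive is semisimple \cite{Jan}. So there is an algebraic correspondence $g$ with $dgd=d$ numerically. By assumption, this also holds in cohomology. Then $gd$ is an idempotent of rank $\rk d$, and Lemma \ref{weil.4} gives
\[
\rk d=\rk W(gd)\leq\rk W(d)\leq\rk d.
\]

(7) Let $Y\subset X$ be such a divisor, with the induced log structure. Restriction is a map of complexes from the first page for $X$ to the first page for $Y$. In total degree $i$, it is a sum of the maps $H^{i-t}(X^{(t)})\to H^{i-t}(Y^{(t)})$. By weak Lefschetz, it is bijective for $i\leq n-2$ and injective for $i=n-1$, in both theories.

Let $d_i$ be the part of $d$ that starts in total degree $i$. For $i\leq n-2$, it follows that $d_i$ has the same rank for $Y$ as for $X$, in each theory. The complex for $Y$ is self-dual by Poincar\'e duality on the strata, so $d_i$ and $d_{2n-3-i}$ have the same rank. Hence \eqref{proof.1} for $X$ implies \eqref{proof.1} for $Y$.

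Theorem \ref{intro.1} is proved. \hfill\qedsymbol

\begin{proof}[Proof of Corollary \ref{intro.2}]
For every prime different from $p$, the first page of \eqref{intro.0} is that of the weight spectral sequence of the generic fiber \cite{RZ}. The Betti numbers of the generic fiber and of the strata do not depend on the prime. Hence neither does the rank $r$ of $d$.

Fix $\ell$ and the corresponding $W$. Choose $g$ as in the proof of (6). Then $gd$ acts on $\ell_0$-adic cohomology as an idempotent of rank $r$. By Lemma \ref{weil.4}, $W(gd)$ has the eigenvalue $1$ with multiplicity $r$. So $\rk W(d)\geq r$, and \eqref{proof.1} holds. Now apply Theorem \ref{intro.1}(5).

For the last assertion, note that pullback along a surjective morphism of connected smooth projective varieties has an algebraic left inverse. Also, the cohomology of a curve of positive genus is a direct summand of that of its Jacobian by algebraic correspondences. Hence there is one abelian variety $A$ such that every $H^*(X^{(t)}\times X^{(t')})$ is a direct summand of a sum of copies of $H^*(A)$, by algebraic correspondences that do not depend on the prime. By Clozel \cite{Clo}, numerical and $\ell_0$-adic homological equivalence agree on $A$ for a set of primes $\ell_0$ of positive density. This property passes to such summands.
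\end{proof}

\end{document}
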